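# The Smallest Dirac Eigenvalues in Strongly Coupled Lattice Gauge Theory and the Real Wishart-Laguerre Ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $\mathrm O(N)$ lattice gauge theory at infinite coupling, in dimension $d\ge3$, with $N_f\ge3$ massless staggered flavours. The number of colours is large but fixed. We prove that, as the volume tends to infinity, the smallest Dirac eigenvalues follow the hard edge of the real Wishart-Laguerre ensemble with even index $\nu=2N_f$, up to one independent positive scale, the chiral condensate. In particular, the joint law of all their ratios converges to the random matrix prediction. The proof combines reflection positivity, a Liouville theorem for stationary zero modes, and loop equations for half-integer powers of characteristic polynomials.

*Keywords: real Wishart matrices, lattice Dirac operator, hard edge universality, chiral symmetry breaking, reflection positivity*

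## 1. Introduction

Much of the interest in the hard edge of Wishart matrices goes back to a conjecture of Shuryak and Verbaarschot [2, 3]. It says that in a gauge theory with broken chiral symmetry, the Dirac eigenvalues of the order of the inverse volume are distributed like the smallest singular values of a Gaussian matrix. The random matrix side of this statement is known in detail. For real matrices, Wirtz, Akemann, Guhr, Kieburg and Wegner [1] supplied the missing smallest eigenvalue distributions, those of even index.

The gauge theory side rests on simulations [4, 5] and on effective Lagrangians [6, 7]. Universality at the hard edge has been derived for invariant ensembles [8] and proved for matrices with independent entries [9]. A lattice Dirac operator is far from both. It has a bounded number of entries per row, it lives in finite dimension, and the quark determinant couples all its entries. At infinite coupling, Salmhofer and Seiler [10] proved chiral symmetry breaking for one flavour and small unitary groups, which does not determine the eigenvalue statistics.

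In the bulk of the spectrum, universality is now known for band matrices of growing width [11] and for random regular graphs of fixed degree [12]. Yang and Yin [13] treat the Anderson model in $d\ge3$ with disorder vanishing as a power of the size, and announce the case of fixed weak disorder. We know of no earlier proof of random matrix statistics for a gauge theory with a fixed gauge group in the infinite volume limit.

Our goal is such a proof, in the real symmetry class and at infinite coupling. The main step is to show that the low modes have isotropic fourth moments. We obtain this without a local law, from reflections of links that leave a few chosen modes exactly unchanged.

Several ideas come from earlier work. Reflection positivity is used as in [10, 14]. Gaussian behaviour of eigenvectors was derived from their local limit, on trees and by another method, by Backhausz and Szegedy [15]. Passing from linear regression to isotropy is the idea of Eaton's theorem [16]. Bourgade and Huang [17] showed how loop equations identify bulk and soft edge statistics. Recovering small singular values from a compression of the inverse is the device of Tao and Vu [9].

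Section 2 states the result. Section 3 contains the bounds on the quark propagator, and section 4 describes the low modes near a typical site. Their isotropy is proved in section 5. In section 6 we take the microscopic limit, and section 7 lists what remains open.

## 2. Formulation of the Problem

Consider the torus $(\mathbb Z/L\mathbb Z)^d$ with $L\in4\mathbb N$ and volume $V=L^d$. We write $x$ for odd sites and $y$ for even sites. Each link $e=(x,y)$ carries $U_e\in\mathrm O(N)$. A star denotes transposition. After absorbing the staggered signs into the links, the Dirac operator is

$$D=\begin{pmatrix}0&W\\-W^*&0\end{pmatrix},$$

where $W(x,y)=U_{xy}$ for neighbours and $W(x,y)=0$ otherwise. Its eigenvalues are $\pm is_j$, where $s_1\le s_2\le\dots$ are the singular values of $W$. At infinite coupling the law of the links is

$$Z^{-1}(\det W)^\nu\prod_e dU_e,\qquad \nu=2N_f, \tag{2.1}$$

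with Haar measures $dU_e$.

Let $x_1\le x_2\le\dots$ be the eigenvalues of a $p\times p$ real Wishart matrix $X$ with density proportional to $\det X^{(\nu-1)/2}e^{-\operatorname{tr}X/2}$. The hard edge process $(\zeta_j)$ is the limit in law of $(2\sqrt{p\,x_j})$ as $p\to\infty$. The density $\mathcal P_\nu$ of $\zeta_1^2$ is the Pfaffian computed in [1].

**Theorem 1.** *Let $d\ge3$ and $N_f\ge3$. There is $N_0(d,N_f)$ such that the following holds for each fixed $N\ge N_0$. Every sequence $L\to\infty$ has a subsequence along which*

$$(Vs_j)_{j\ge1}\longrightarrow(\zeta_j/\Sigma)_{j\ge1}$$

*in finite-dimensional distributions, where $\Sigma$ is independent of $(\zeta_j)$ and $0<\Sigma<\infty$ almost surely. In particular, $(s_j/s_1)_j$ converges in law to $(\zeta_j/\zeta_1)_j$ without passing to a subsequence.*

Thus, given $\Sigma$, the limit of $(\Sigma Vs_1)^2$ has density $\mathcal P_{2N_f}$. The scale is the Banks–Casher condensate [18]. It arises as a limit of $V^{-1}\operatorname{tr}(D+\mu/V)^{-1}$, with $L\to\infty$ followed by $\mu\to\infty$. We do not exclude a coexistence of phases, so we do not claim that $\Sigma$ is deterministic.

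We use the following notation. The norm $\|\cdot\|$ of a matrix is the Hilbert–Schmidt norm, and $\operatorname{Av}$ is an average over sites or links. Put

$$\mathcal V=V/2,\quad H=\mathcal VW,\quad \lambda_j=\mathcal Vs_j,\quad G=W^{-1},\quad T=H^{-1},\quad g_e=U_eG(y,x),$$

$$R_b=(H^*H+b)^{-1},\qquad \tau(b)=\operatorname{tr}R_b .$$

The singular vectors are normalised by $\operatorname{Av}|\varphi_j|^2=\operatorname{Av}|\psi_j|^2=1$, so that

$$G(y,x)=\sum_j\psi_j(y)\varphi_j(x)^*/\lambda_j .$$

An odd translation exchanges left and right, so each statement below has a mirror image. Constants $C$ are independent of $L$. Constants $c_0,C_0$ depend on $d$ and $\nu$ only. We pass to subsequences freely.

## 3. Reflection Positivity and the Quark Propagator

### 3.1. One-Link Integral

Attach Grassmann variables $\chi_a^i$, with $a\le\nu$ and $i\le N$, to each site, and declare their monomials orthonormal. Let $\mathfrak A$ be the real commutative algebra of $\mathrm O(N)$ invariants. It is generated by $M_{ab}=\sum_i\chi_a^i\chi_b^i$. Expanding the exponential gives

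$$I:=\int dU\,e^{i\sum_a\chi_a\cdot U\chi_a'}=\sum_\alpha e_\alpha\otimes e_\alpha ,$$

where $(e_\alpha)$ is an orthonormal basis of $\mathfrak A$.

We identify kernels in $\mathfrak A\otimes\mathfrak A$ with operators on $\mathfrak A$, so that $I$ is the identity. A kernel is positive if it is a sum of terms $f\otimes f$. Products of positive kernels, taken in the algebra, are positive. Let $P=\sum_{a<b}M_{ab}\otimes M_{ab}$.

**Lemma 2.** *The kernel $e^{-JP}I$ is positive for $J=c_0/N$.*

*Proof.* Let $\mathcal C=\sum_{a<b}M_{ab}M_{ab}^*$ act on the first factor, so that $\mathcal CI=PI$. This is a second order differential operator. It is strictly positive in positive degree, because the $M_{ab}$ generate $\mathfrak A$.

Put $E_{ab}=\sum_i\chi_a^i\,\partial/\partial\chi_b^i$. Reordering and $\mathrm O(N)$ invariance give $2\mathcal C=(N+\nu-1)\sum E_{aa}-\sum E_{ab}E_{ba}$ on $\mathfrak A$. On the $\mathrm{GL}(\nu)$ component of highest weight $\mu$, where $0\le\mu_a\le N$, the operator $\mathcal C$ therefore equals

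$$\tfrac12\sum_a\mu_a(N-\mu_a+2a-2).$$

Hence $\mathcal C\le C_0N^2$. Multiplication by $M_{ab}$ adds two boxes to $\mu$ and raises this value by at most $N+2\nu$. So $[\mathcal C,P]K\le(N+2\nu)PK$ for every positive kernel $K$ commuting with $\mathrm{GL}(\nu)$. The double commutator $[[\mathcal C,P],P]$ is multiplication by a fixed multiple of $\operatorname{tr}(MM'MM')$, which lies between $\pm C_0P^2$.

Let $K_n$ be the part of $e^{-JP}I$ of degree $n$ in $M$. It commutes with $\mathrm{GL}(\nu)$ and hence with $\mathcal C$. The identity $\mathcal CI=PI$ becomes

$$\mathcal CK_n=PK_{n-1}-J[\mathcal C,P]K_{n-1}-\tfrac12J^2[[\mathcal C,P],P]K_{n-2}.$$

We claim that $\mathcal CK_n\ge\frac14PK_{n-1}$, which gives $K_n\ge0$ inductively. If the claim holds up to $n-1$, then $PK_{n-2}\le C_0N^2K_{n-1}$. The right-hand side is thus at least $(1-J(N+2\nu)-C_0J^2N^2)PK_{n-1}$. A small $c_0$ closes the induction. ∎

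### 3.2. Infrared Bounds

Let $\ell$ be the Berezin integral at one site. Then $Z=\ell^{\otimes V}(\prod_eI_e)$. Put $\sigma_f=M_{2f-1,2f}$ for the flavour $f$. A source $\exp\sum_zj(z)\sigma_f(z)$ inserts into (2.1) the factor

$$\mathcal Z(j)=\det(1+j_{\rm even}\,G\,j_{\rm odd}\,G^*).$$

We first bound $Z$ from below. For $\nu=2$ we have $I=\sum_k\frac{(N-k)!}{k!\,N!}\sigma^k\otimes\sigma^k$ and $|\ell(\sigma^N)|=N!$, so $Z$ is a sum of non-negative terms. Keep the term with $k\approx N/3$ on each of three disjoint perfect matchings. Stirling's formula gives $(4/3)^{N-o(N)}$ per pair of sites. By Jensen's inequality, for our $\nu$ and large $N$,

$$Z\ge(5/4)^{\nu N\mathcal V/2}. \tag{3.1}$$

Since $I$ is positive, these sums obey the Cauchy–Schwarz inequality across every plane bisecting links. We use its two standard consequences [14].

- *Chessboard estimate.* Tile the torus by congruent boxes, an even number in each direction, and make a reflection symmetric modification in each box. The modulus of the resulting sum is at most the geometric mean of the sums in which one of these modifications is repeated in every box.
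- *Gaussian domination.* Suppose that each link kernel is a positive kernel times $e^{-J(\sigma_f-\sigma_f')^2/2}$, with identical real one-site factors. Then shifting $\sigma_f$ by a real function inside the Gaussian factors does not increase the sum.

The sum with $F\in\mathfrak A$ inserted at every site is at most $(C\|F\|)^V$. So the chessboard estimate and (3.1) bound the expectation of one-site insertions $F_z$ by $\prod_zC\|F_z\|$. Expanding $\prod_z(1+(e^{\mu(\sigma_1+\sigma_2)}-1))$ gives $\mathbb E\mathcal Z(\mu)^2\le e^{C|\mu|V}$ for a constant source $\mu$. By Lemma 2, Gaussian domination applies to two flavours in the presence of this source. For every real $j$ we obtain

$$\mathbb E\,\mathcal Z(j)^2\le\exp\Big(C\Big|\sum_zj(z)\Big|+J^{-1}(j,(-\Delta)^{-1}j)\Big). \tag{3.2}$$

Here $\Delta$ is the lattice Laplacian, inverted on functions of mean zero.

**Proposition 3.** *Let $\Lambda=\max_jj/\lambda_j$, and let $B$ be a cube of side $R\ge2$. Uniformly in all sites,*

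$$\mathbb E\|G(y,x)\|^6\le C,\qquad \mathbb P(\Lambda>t)\le Ct^{-6}, \tag{3.3}$$

$$\mathbb E\big\|(\operatorname{Av}_{y\in B}-\operatorname{Av}_y)\,G(y,x_1)^*G(y,x_2)\big\|^2\le CR^{2-d}. \tag{3.4}$$

*Proof.* The sixth moment is the expectation of $\sigma_1\sigma_2\sigma_3$ inserted at $x$ and at $y$. It also controls $\lambda_1^{-2}\le\operatorname{Av}\|G\|^2$. For $l\ge2$, the constant source $l/\mathcal V$ gives $\mathbb P(\lambda_l\le l/t)\le(Ct^{-4})^l$. This proves (3.3).

Let $f$ be the signed weight on even sites that represents $\operatorname{Av}_{y\in B}-\operatorname{Av}_y$. Since $d\ge3$, we have $(f,(-\Delta)^{-1}f)\le CR^{2-d}$. For $j=tf+\delta_{x_1}+\delta_{x_2}$ one has $\mathcal Z(j)=\det(1+tA)$, where the symmetric matrix $A$ has blocks $\sum_yf(y)G(y,x_a)^*G(y,x_b)$. By (3.2) this polynomial is bounded in $L^2$ for $|t|\le R^{(d-2)/2}$. The resulting bounds on its first two coefficients give $\mathbb E\operatorname{tr}A^2\le CR^{2-d}$. ∎

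### 3.3. Absence of a Symmetric Phase

**Proposition 4.** *For large $N$, no limit law of $\|T\|$ has an atom at zero.*

*Proof.* Suppose there is an atom of mass $p_0>0$. Choose $\varepsilon_L\to0$ so that $\Omega=\{\|T\|\le\varepsilon_L\}$ has probability tending to $p_0$. Let $\mathbb E_0$ refer to a limit law of $(U,G)$ on $\mathbb Z^d$, conditioned on $\Omega$. We derive incompatible bounds on $\mathbb E_0\|g\|^2$.

Place $K$ copies of a local modification at independent uniform positions. On $\Omega$, the blocks of $G$ between different copies vanish in probability. The ratio of determinants therefore factorises, with factors that are independent given $U$. Suppose the ratio is non-negative and its unconditional mean is at most $z^K+o(1)$. Fatou's lemma and Jensen's inequality give $p_0(\mathbb E_0[\text{one factor}])^K\le z^K$. Letting $K\to\infty$,

$$\mathbb E_0[\text{one factor}]\le z. \tag{3.5}$$

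*Upper bound.* By (3.2) and (3.5), $\mathbb E_0\mathcal Z(\Delta h)^2\le e^{(h,-\Delta h)/J}$ for finitely supported $h$. Put $\gamma(x-y)=\mathbb E_0\|G(y,x)\|^2$, with $\gamma=0$ on even vectors. The second order in $h$ gives $(\Delta h,\gamma*\Delta h)\le(h,-\Delta h)/J$.

Let $\epsilon(p)$ be the symbol of $-\Delta$, and let $\pi$ stand for $(\pi,\dots,\pi)$. Since $\hat\gamma(p+\pi)=-\hat\gamma(p)$, away from $0$ and $\pi$ we have

$$-\frac1{J\epsilon(p+\pi)}\le\hat\gamma(p)\le\frac1{J\epsilon(p)}.$$

As $\gamma$ is bounded, the two exceptional points can only contribute a constant on odd vectors. By (3.4) and the definition of $\Omega$, this constant is zero. Hence $\mathbb E_0\|g\|^2\le C_0N$.

*Lower bound.* Resampling one link of a configuration in $\Omega$ changes $T$ by $o(1)$ in probability. So $\Omega$ is asymptotically invariant under this operation, and $\mathbb E_0$ is invariant. Write

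$$\mathbb E_0\det(1+(t-1)g)^\nu=\sum_{n=0}^{\nu N}q_nt^n .$$

We claim that $q_n\ge0$. By resampling, continuity and the singular value decomposition, it suffices to consider $\int\det(A+tU)^\nu dU$ with $A$ diagonal and non-negative. Its coefficients are $\ell\otimes\ell$ applied to a homogeneous part of $I$ times the even part of $e^{i\sum\chi_a\cdot A\chi'_a}$. Both kernels are positive, which proves the claim. Thus $(q_n)$ is a probability law, with mean $\nu\mathbb E_0\operatorname{tr}g=\nu N/2d$.

Now multiply by $t$ all links of a perfect matching made of parallel links in columns. By Hadamard's inequality, the partition function is then at most $(t^2+2d)^{\nu N\mathcal V/2}$. Take $t^2=16d$. The chessboard estimate with $2\times1\times\dots\times1$ boxes, together with (3.1) and (3.5), gives

$$\sum_nq_nt^n\le(0.9\,t^2)^{\nu N/2}.$$

So $n\le(1-c_0)\nu N$ with probability tending to one as $N\to\infty$. Given the mean of $n$, this yields $\sum q_n\,n(\nu N-n)\ge c_0N^2$.

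On the other hand, $\sum q_n\,n(n-1)=\mathbb E_0[\nu^2(\operatorname{tr}g)^2-\nu\operatorname{tr}g^2]$. Integration by parts on $\mathrm O(N)$ gives

$$\mathbb E_0\big[(N-1)\operatorname{tr}g-(\operatorname{tr}g)^2\big]=\mathbb E_0\big[\tfrac\nu2\|g-g^*\|^2-\|g\|^2\big].$$

Therefore $\sum q_n\,n(\nu N-n)\le C_0(N+\mathbb E_0\|g\|^2)\le C_0N$. This is a contradiction for large $N$. ∎

## 4. Local Structure of the Low Modes

We look at the system from one or two independent uniform roots and let $L\to\infty$.

A *right field* is either $u=Gw/\sqrt{\mathcal V}$, with $w$ a standard Gaussian vector, or $u=G(\cdot,x')c$, with $x'$ at the other root and $c\in\mathbb R^N$ Gaussian. We call the first kind Gaussian. It equals $\sum_j\xi_j\psi_j/\lambda_j$ with independent standard normal $\xi_j$. *Left fields* $v$ are defined in the same way from $G^*$.

By (3.3) we can take a joint limit law of $U$, $G$, the fields and the modes near the roots. We include the *macroscopic variables*: the $\lambda_j\in(0,\infty]$, the $\xi_j$, and the full lattice averages used below. The limit has three properties.

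1. It is stationary under even translations. Moreover $Wu=0$, $W^*v=0$, $\sum_{e\ni x}g_e=1$ and $\sum_{e\ni y}\operatorname{tr}g_e=N$.
2. By (3.4), averages of $u_i\cdot u_j$ over growing cubes converge to the macroscopic Gram matrix. The same holds for modes with finite $\lambda_j$.
3. The law of $U$, $G$ and the fields is preserved if one link is resampled with density proportional to $\det(1+(U_e'-U_e)G(y,x))^\nu$, and $G$ and the fields are updated by the resolvent identity. One may also resample within the current component of $\mathrm O(N)$.

By property 3, a matrix $A$ that is rational in these data almost surely has locally constant rank as a link varies. Hence

$$\delta A\,(\ker A)\subset\operatorname{ran}A \tag{4.1}$$

for each variation $\delta U_e=XU_e$ with $X$ antisymmetric. We write $u=(u_1,\dots,u_k)$ and $v=(v_1,\dots,v_k)$ for tuples of fields, each of one kind, with $k\le10$.

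**Lemma 5.** *For large $N$ the following hold almost surely.*

*(i) For every $y$, the kernel of the $N\times k$ matrix $u(y)$ is that of the macroscopic Gram matrix. The blocks $G(y,x')$ between the two roots are non-zero.*

*Suppose in addition that all $\lambda_j$ are almost surely finite.*

*(ii) Let $y_1,y_2,\dots$ be the neighbours of $x$, in any order, and let $a_i=U_{xy_i}u(y_i)$. Then $[a_1,a_2,v(x)]$ has rank $3k$.*

*(iii) Let $g_I$ be the sum of $g_e$ over a set $I$ of one or two links at $x$. Then $1-g_I-g_I^*$ has rank greater than $8$.*

*Proof.* (i) Put $\mathcal K(y)=\ker u(y)$ and $\mathcal K(x)=\bigcap_{y\sim x}\mathcal K(y)$. For $e=(x,y)$ let $d_e=\dim\mathcal K(y)-\dim\mathcal K(x)\ge0$. Averaging over the direction of $e$, property 1 gives

$$\mathbb E[d_e\operatorname{tr}g_e]=\frac N{2d}\,\mathbb E d_e . \tag{4.2}$$

If $d_e>0$, there are $c\in\mathcal K(y)$ and $y'\sim x$ with $u(y')c\ne0$. Vary the link $(x,y')$. By (4.1), $G(y,x)XU_{xy'}u(y')c\in\operatorname{ran}u(y)$ for all $X$. So $g_e$ has rank at most $11$.

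Resample $U_e$ within its component. This almost surely preserves $d_e$. When $d_e>0$ the density is proportional to $p^\nu$, where $p$ is a polynomial of degree at most $11$ in an $11\times11$ corner of $U_e'$, in suitable bases. The new $\operatorname{tr}g_e$ is $(\mathcal Ep)/p$, with $\mathcal E$ the Euler operator. The modulus of its mean is at most $\|\mathcal Ep\|_{L^\nu}/\|p\|_{L^\nu}$.

This ratio is at most $C_0$. Indeed, $\sqrt N$ times the corner converges with all moments to a Gaussian matrix, and norms on a fixed space of polynomials are equivalent. For $N>2dC_0$, (4.2) forces $d_e=0$. Thus $\mathcal K(y)$ is constant, and property 2 identifies it.

The Gram matrix $\operatorname{Av}_yG(y,x')^*G(y,x')$ is the conditional covariance of a Gaussian left field at $x'$. By Proposition 4 and what we just proved, it is non-zero. Hence $G(y,x')\neq0$. If all $\lambda_j$ are finite, this matrix has rank at least $10$, so tuples of both kinds have full rank at every site.

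(ii) Choose $N\times k$ matrices $b_1,b_2$ with columns orthogonal to $a_1,a_2,a_3$, and put $b_3=-b_1-b_2$. Vary three links by $X_i=b_ia_i^+-(b_ia_i^+)^*$, where $a_i^+$ is a left inverse of $a_i$. This leaves $u$ unchanged and gives $\delta a_i=b_i$. By (4.1), $[a_1,a_2]$ has full rank.

Next suppose that $a_1c=v(x)c'\ne0$. Varying link $i$ gives

$$\delta a_1=(\delta_{i1}-g_1)Xa_i,\qquad \delta v(x)=g_i^*Xv(x).$$

For $i=1$, (4.1) shows that $1-g_1-g_1^*$ has rank at most $2k+1$. For $i=2$, take $X$ with $Xa_1c=0$. Since $a_1c$ and $a_2c$ are independent, (4.1) shows that $g_1$ has rank at most $2k+2$. The two bounds are incompatible for large $N$.

Thus each $[a_i,v(x)]$ has full rank. We can now repeat the first argument with $a_i^+v(x)=0$ and $b_i\perp v(x)$. This also leaves $v$ unchanged, and proves (ii).

(iii) Vary a link $(x',y')$ at the other root. Then $\delta g_I=-AXB$, where $A=\sum_{i\in I}U_{xy_i}G(y_i,x')$ and $B=U_{x'y'}G(y',x)$. If the rank were at most $8$, the symmetric part of $AXB$ would vanish as a form on a subspace of codimension $8$. Its rank would then be at most $16$. Take $X=\sum_{i\le5}c_{2i-1}\wedge c_{2i}$ with Gaussian $c_i$. By (ii), the twenty vectors $Ac_i,B^*c_i$ are independent, so that rank is $20$. ∎

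## 5. Reflections of Links and Isotropy

Fix a set $I$ of links at an odd site $x$ and a unit vector $n=n_x$. The *flip* at $x$ multiplies these links from the left by $1-2nn^*$. It changes $W$ into $W-2n_xr_x^*$, where

$$r_x^*u=n_x\cdot\sum_{i\in I}U_{xy_i}u(y_i).$$

We choose the marks $(I,n_x)$ independently at different sites, in one of two ways.

- **Setting A.** The set $I$ is one uniformly chosen link, and $n_x$ is uniform on the sphere. Put $F=\nu/2$.
- **Setting B.** The set $I$ consists of one or two fixed directions. We adjoin Gaussian fields $u=(u_1,u_2)$ and $v=(v_1,v_2)$. The vector $n_x$ is uniform on the unit sphere of the *free space*, the orthogonal complement of $\sum_{i\in I}U_{xy_i}u(y_i)$ and $v(x)$. Put $F=\nu/2+2$.

In setting B, the density of $(U,u,v)$ is proportional to

$$(\det W)^{\nu+4}e^{-\mathcal V(\|Wu\|^2+\|W^*v\|^2)/2}.$$

Flips at fixed $u,v$ preserve $Wu$, $W^*v$, the free spaces and Haar measure.

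In both settings, flips in a set $S$ of sites generate a discrete cube of configurations. Conditionally on this cube, the law of the configuration is proportional to $(\det W)^{2F}$. Flipping $A\subset S$ multiplies $\det W$ by the principal minor

$$p(A)=\det\mathbf M_{AA},\qquad \mathbf M_{xx'}=\delta_{xx'}-2r_x^*Gn_{x'} .$$

For two sites $x,x'$, arrange in a $2\times2$ matrix the four values of $p^F$ obtained by flipping them or not. Let $\Xi_{xx'}\in[0,1]$ be the modulus of its determinant divided by its squared norm. It measures the interaction of the two flips.

### 5.1. Principal Minors

**Lemma 6.** *Let $\mathbf M$ be a real $K\times K$ matrix and $q\in\mathbb R^K$. Put*

$$X=(\mathbf M-\operatorname{diag}q)\operatorname{diag}(1+|q|)^{-1/2},\qquad \eta=\log\det(1+|X|).$$

*For $0<\varepsilon<1$, the mean of $\sum_{x\ne x'}\Xi_{xx'}$ under the law proportional to $p^{2F}$ is at most $CK^{3/2}(1+\varepsilon K+\eta/\varepsilon)^{1/2}$.*

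*Proof.* On $\{0,1\}$ define the functions $e_x=(1,q_x)$ and $o=(0,1)$. Let $w_x$ be the $\ell^{2F}$ norm of $e_x$, and let $w=\prod w_x$. Then $p=p_1$, where

$$p_t=\sum_Bt^{|B|}\det(\mathbf M-\operatorname{diag}q)_{BB}\ \bigotimes_{x\in B}o\ \bigotimes_{x\notin B}e_x .$$

For $s\ge1$ we have $\sum_Bs^{|B|}|\det X_{BB}|\le\det(1+s|X|)\le e^{s\eta}$. Hence $\|p_t\|_{2F}\le we^{C\eta}$ for $|t|=2$.

For a lower bound, take a functional $l_x$ of norm $1/w_x$ with $l_x(e_x)=1$. Let $\delta_0$ be evaluation at $0$. Apply to $p$ the functional

$$\bigotimes_x\big((1-z_x)l_x+z_x\delta_0\big),\qquad z_x=(\varepsilon/w_x)^{1-\zeta}.$$

The result is analytic in $\zeta$ and equals $p(\emptyset)=1$ at $\zeta=1$. On $\operatorname{Re}\zeta=0$ its modulus is at most $\|p\|_{2F}\,w^{-1}e^{2\varepsilon K}$. On $\operatorname{Re}\zeta=3/2$, each factor sends $e_x$ to $1$ and $o$ to a number of modulus at most $2(\varepsilon w_x)^{-1/2}$. The modulus there is thus at most $e^{C\eta/\varepsilon}$. The three lines theorem gives

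$$\|p\|_{2F}\ge we^{-2\varepsilon K-C\eta/\varepsilon}.$$

Let $\Pi_x$ be the orthogonal projection onto $e_x^F$ in the coordinate $x$, and let $\mathcal N=\sum_x(1-\Pi_x)$. The coefficient of $t^k$ in $p_t^F$ lies in the spectral subspace $\{\mathcal N\le k\}$. By Cauchy's estimate, the part of $p^F$ in $\{\mathcal N>k\}$ has $\ell^2$ norm at most $2^{-k}w^Fe^{C\eta}$. Hence $\Phi=p^F/\|p^F\|_2$ satisfies

$$(\Phi,\mathcal N\Phi)\le C(1+\varepsilon K+\eta/\varepsilon).$$

The determinant of a $2\times2$ matrix is at most its norm times its distance to the matrices of rank one. So the mean of $\Xi_{xx'}$ is at most $\|(1-\Pi_x)\Phi\|_2$. Summing and using Cauchy–Schwarz proves the lemma. ∎

For a mass $m\in[1/\mathcal V,1]$ put $K=m\mathcal V$ and

$$h=m^2(WW^*+m^2)^{-1},\qquad G_m=G(1-h),$$

$$\theta_x=\frac{n_x\cdot hn_x}m,\qquad q_x=1-2r_x^*G_mn_x,\qquad \vartheta_x=\frac{\theta_x}{1+|q_x|}.$$

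Here $\theta_x$ is a local spectral density at the scale $m$, and

$$\operatorname{Av}\theta_x\le K\tau(K^2)\le\pi\Lambda/2 . \tag{5.1}$$

**Lemma 7.** *Fix a configuration with its marks, and two sets $B_1,B_2$ of odd sites. Let $S$ contain each odd site independently with probability $m$, and let $S'\subset S\cap(B_1\cup B_2)$. Suppose that $\Lambda$ stays bounded while*

$$K\to\infty,\qquad \mathcal V^{-1}\sum_{x\in B_1}\vartheta_x\to0,\qquad |B_2|/\mathcal V\to0 .$$

*Then the mean of $K^{-2}\sum_{x\ne x'\in S'}\Xi_{xx'}$ over the cube of $S'$ tends to zero in probability.*

*Proof.* By Lemma 6 it suffices to show that $\eta=o(K)$. Collect the vectors $r_x,n_x$ into matrices $\mathbf r,\mathbf n$. Then $\mathbf M-\operatorname{diag}q$ is $-2$ times the sum of $(\mathbf r^*G)(h\mathbf n)$ and the off-diagonal part of $\mathbf r^*G_m\mathbf n$.

Consider the columns in $S\cap B$, with their weights $(1+|q_x|)^{-1/2}$, and put $\kappa=\mathcal V^{-1}\sum_B\vartheta_x$. We use $|G_mn_x|^2\le\theta_x/m$ and $|hn_x|^2\le m\theta_x$. Averaging over $S$ gives these bounds on squared norms:

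- $C\kappa K$ for the off-diagonal part;
- $m\kappa K$ for $h\mathbf n$;
- $Cm\mathcal V^2\Lambda^2/j$ for $\mathbf r^*G$ with its first $j-1$ modes removed.

The $j$th singular value of a matrix is at most its norm divided by $\sqrt j$. By the singular value inequalities for sums and products, the $j$th singular value of this block of $X$ has mean at most $C(1+\Lambda)\sqrt\kappa\,(K/j)^{3/2}$ for $j\le2K$.

For $B_1$ we have $\kappa\to0$. For $B_2$, $\kappa$ is bounded by (5.1) and the rank is $o(K)$. Each block therefore contributes $o(K)$. Finally, $\log\det(1+|\cdot|)$ is subadditive [19] and decreases on passing to a submatrix. ∎

### 5.2. Spectral Density at the Origin

**Proposition 8.** *In the limit law, $\lim_{\kappa\to0}\limsup_{b\to\infty}\mathbb P(\sqrt b\,\tau(b)<\kappa)=0$. In particular, all $\lambda_j$ are almost surely finite.*

*Proof.* Use setting A. For sites $x,x'$ at the two roots, $\Xi_{xx'}$ can vanish only if

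$$\mathbf M_{xx'}\mathbf M_{x'x}=0\qquad\text{or}\qquad \mathbf M_{xx'}\mathbf M_{x'x}=2\mathbf M_{xx}\mathbf M_{x'x'} . \tag{5.2}$$

By Lemma 5(i), the left-hand side is a non-zero polynomial in $n_x,n_{x'}$. As a quadratic form in $n_x$ it has rank at most two. The forms $\mathbf M_{xx}=n_x\cdot(1-2g_e)n_x$ of the links at $x$ add up to $(2d-2)|n_x|^2$. For $N>4d$ one of them has rank greater than two. So (5.2) fails with positive probability over the marks. It follows that the average $\bar\Xi$ of $\Xi$ over all pairs of sites and all marks has an almost surely positive limit.

Take $K=\sqrt b$ and $S'=S$. The sample average $K^{-2}\sum_{x\ne x'\in S}\Xi_{xx'}$ differs from $\bar\Xi$ by $O(K^{-1/2})$ in $L^2$. On $\{\sqrt b\,\tau(b)<\kappa\}$, Lemma 7 and (5.1) make its mean over the cube arbitrarily small, outside an event of small probability. This mean is a conditional expectation of the sample average. By Markov's inequality, $\bar\Xi$ is then small too, which proves the claim. ∎

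All parts of Lemma 5 are now available.

### 5.3. Stationary Zero Modes

Use setting B in the limit law. A *factor* is a square integrable field that is a translation covariant measurable function of $(U,u,v)$.

**Proposition 9.** *If a factor $\hat u$ satisfies $W\hat u=0$, then $\hat u=u\gamma$ for a translation invariant random vector $\gamma\in\mathbb R^2$.*

*Proof.* Put $\alpha=r_x^*\hat u$ at the root $x$. A superscript $\flat$ means evaluation after the flip at $x$. By Lemma 5(iii), $\mathbf M_{xx}\neq0$ almost surely, because the free space has codimension four. So the flip preserves null sets. We shall show that $\alpha=0$.

*Step 1: as $m\to0$, $\theta_x\to0$ in probability on $\{\alpha^\flat\ne0\}$.*

In finite volume, let $S$ be an independent Bernoulli set of density $\rho=\varepsilon m$. Let $U'$ be a second, conditionally independent sample from its cube. Both samples have the original law and are independent of $S$.

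For $x\in S$, let $\pi_x$ be the conditional probability, given the first sample, that the two samples differ at $x$. Given the cube and the state of $x$, the mean of $\mathbf M_{xx}^{2F}$ is $\pi_x/(1-\pi_x)$. For $\delta\le1/2$, Markov's inequality gives

$$\mathbb P(\pi_x\le\delta\mid x\in S)\le2\,\mathbb P(\mathbf M_{xx}^{2F}\le4\delta). \tag{5.3}$$

So flips occur with a probability that does not degenerate as $\rho\to0$.

Let $L\to\infty$, and use the scalar product $(f,f')=\mathbb E\,f(x)\cdot f'(x)$ of stationary fields. Put $z=\hat u(U')-\hat u(U)$. Approximating $\hat u$ by a local function shows that $\|z\|\to0$ as $\rho\to0$. Both fields are zero modes of their own operators, so

$$Wz=s,\qquad s(x)=-2\alpha(U')\,n_x\,1_{\{x\text{ flipped}\}},\qquad \|s\|\le C\sqrt\rho .$$

Define $t(x)=1_{\{x\in S\}}\,n_x\operatorname{sign}(\alpha^\flat)/(1+\theta_x)$. This is $1_S$ times a bounded field independent of $S$. Let $h_{\rm off}$ be $h$ without its diagonal blocks. Computing second moments in $S$, and using $h^2\le h\le1$, gives

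$$(t,ht)\le2\rho m,\qquad \|1_Sh_{\rm off}t\|^2\le C\rho^2m .$$

The operator $h^{1/2}W$ has norm at most $m$, so $|(t,hs)|\le m\|z\|\sqrt{2\rho m}$. The off-diagonal part of $(t,hs)$ is at most $C\rho\sqrt{\rho m}$. Dividing the diagonal part by $\rho m$, we find

$$\Big|\mathbb E\Big[\frac{\theta_x}{1+\theta_x}\operatorname{sign}(\alpha^\flat)\,\alpha(U')\,1_{\{x\text{ flipped}\}}\Bigm|x\in S\Big]\Big|\le C\big(\sqrt\varepsilon+\|z\|/\sqrt\varepsilon\big).$$

When $x$ is flipped, $\alpha(U')-\alpha^\flat\to0$ in probability, again by local approximation. The variables $\alpha(U')$ have a fixed law and so are uniformly integrable. Let $m\to0$ and then $\varepsilon\to0$. With (5.3), this proves step 1.

*Step 2: $\alpha=0$.*

The flip multiplies $\det(WW^*+m^2)$ by $q_x^2+4\theta_x\tilde\theta_x$, where $\tilde\theta_x=m\,r_x^*(W^*W+m^2)^{-1}r_x$. It does not change the cofactor in the direction $n_x$. Hence

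$$\theta_x^\flat=\frac{\theta_x}{q_x^2+4\theta_x\tilde\theta_x},\qquad \vartheta_x^2\le\theta_x\theta_x^\flat(1+4\theta_x\tilde\theta_x).$$

All factors on the right are tight, by (5.1) and its mirror image. Step 1 and its flipped version show that $\vartheta_x\to0$ in probability on the flip invariant event $\mathcal O=\{\alpha\ne0\}\cup\{\alpha^\flat\ne0\}$.

Approximate $\mathcal O$, up to probability $\delta$, by a flip invariant local event whose boundary is a null set. Return to finite volume, with $S$ of density $m$. Let $S'$ consist of the sites of $S$ at which this event holds and which have no other point of $S$ within its range. Then $S'$ is constant on the cube.

Apply Lemma 7, splitting the sites where the event holds into $B_1$ and $B_2$ according to whether $\vartheta_x\le\delta$. Let $L\to\infty$, then $m\to0$, then $\delta\to0$. For two independent roots we obtain

$$\mathbb E[1_{\mathcal O}(x)1_{\mathcal O}(x')\,\Xi_{xx'}]=0 .$$

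By Lemma 5(ii), the bilinear forms $\mathbf M_{xx'}$ and $\mathbf M_{x'x}$ have rank at least $10$. On the free spaces they have rank at least two, so they are irreducible polynomials. Thus (5.2) almost surely fails, and $\Xi_{xx'}>0$. The roots are conditionally independent and identically distributed, so both lie in $\mathcal O$ with probability at least $\mathbb P(\mathcal O)^2$. Hence $\mathbb P(\mathcal O)=0$.

*Step 3.* We have shown that $\sum_{i\in I}U_{xy_i}\hat u(y_i)$ lies in the span of $\sum_{i\in I}a_i$ and $v(x)$, for all $I$ of size one or two. By Lemma 5(ii) there is $\gamma_x$ such that

$$\hat u(y)-u(y)\gamma_x\in\operatorname{ran}U_{xy}^*v(x)\quad\text{for all }y\sim x .$$

Compare two neighbours $x,x'$ of the same $y$. The mirror image of Lemma 5(ii) gives $\gamma_x=\gamma_{x'}$ and $\hat u(y)=u(y)\gamma_x$. ∎

### 5.4. Fourth Moments of the Modes

On a link $e=(x,y)$ write $\varphi_j=\varphi_j(x)$ and $\tilde\psi_l=U_e\psi_l(y)$. From now on, $X$ runs over an orthonormal basis of the antisymmetric matrices.

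**Proposition 10.** *There are random variables $c,c_1\in(0,\infty)$ such that, in the limit,*

$$\operatorname{Av}_e\sum_X(\varphi_j\cdot X\tilde\psi_l)(\varphi_{j'}\cdot X\tilde\psi_{l'})=c\,\delta_{jj'}\delta_{ll'},$$

$$\operatorname{Av}_e(\varphi_j\cdot\varphi_{j'})(\tilde\psi_l\cdot\tilde\psi_{l'})=c_1\delta_{jj'}\delta_{ll'} .$$

*Proof.* Let $\Theta(\varphi_j,\varphi_{j'};\psi_l,\psi_{l'})$ be either average. By (3.3), the quartic expressions are uniformly integrable when the relevant $\lambda$'s are bounded. So a macroscopic average is the expectation at the root given the macroscopic variables.

In particular, $\Theta(v_1,v_2;u_1,\psi_l)$ is the conditional mean of $f\cdot\psi_l$, for a cubic factor $f$ that does not depend on $l$. Decompose $f$ orthogonally along $\ker W$ and $\overline{\operatorname{ran}W^*}$ in the Hilbert space of factors. The second part contributes nothing, because $W\psi_l=0$. The first part is $u\gamma$, by Proposition 9. Property 2 of section 4 now gives

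$$\Theta(v_1,v_2;u_1,\psi_l)=(\bar\gamma_1\xi_l^1+\bar\gamma_2\xi_l^2)/\lambda_l\quad\text{for all }l .$$

Here $\xi^i$ are the Gaussian coordinates of $u_i$, and $\bar\gamma$ is the conditional mean of $\gamma$.

So all $3\times3$ minors of the three sequences $\Theta(v_1,v_2;u_1,\psi_l)$, $\xi^1_l/\lambda_l$ and $\xi^2_l/\lambda_l$ vanish. Expand the fields in modes; the series converge by (3.3). The Gaussian coordinates are independent of the tensor $\Theta$, so we may compare coefficients. This shows that $\Theta$ is proportional to $\delta_{ll'}$, with a coefficient independent of $l$. The mirror argument gives the factor $\delta_{jj'}$. Finally, $c$ and $c_1$ are positive because $v_1(x)$ and $U_eu_1(y)$ are independent, by Lemma 5(ii). ∎

## 6. Microscopic Origin Limit

### 6.1. Integration by Parts

For a matrix $A$ of the same shape as $W$, put $A_e=\mathcal VA(x,y)U_e^*$. Let $\partial_{e,X}$ be the derivative along $\delta U_e=XU_e$, and let $\langle\cdot,\cdot\rangle$ be the trace scalar product. If $A$ is smooth and vanishes near $\det W=0$, invariance of Haar measure gives

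$$\mathbb E\,\mathcal DA=0,\qquad \mathcal DA=\operatorname{Av}_e\sum_X\big(\partial_{e,X}+\nu\operatorname{tr}(g_eX)\big)\langle X,A_e\rangle . \tag{6.1}$$

We compare $\mathcal D$ with the divergence for a full matrix,

$$\operatorname{div}A=\sum_{i,k}\partial A_{ik}/\partial H_{ik}+\nu\operatorname{tr}(TA).$$

A term $L_1\,\delta H\,L_2$ in $\delta A$ contributes $\operatorname{tr}L_1\operatorname{tr}L_2$ to this divergence. A term $L_1\,\delta H^*L_2$ contributes $\operatorname{tr}(L_1^*L_2)$.

Our test fields are built from $f_b=HR_b$, for which

$$\delta f_b=b(HH^*+b)^{-1}\delta H\,R_b-f_b\,\delta H^*f_b . \tag{6.2}$$

A difference $Y=f_{b_1}-f_{b_2}$ has the form $T^*\Phi T^*$ with $\Phi$ bounded. For any $A=T^*\Phi T^*$,

$$\delta A=-T^*\delta H^*A-A\,\delta H^*T^*+T^*\delta\Phi\,T^* .$$

Collect the contributions to $\mathcal DA$ of the first two terms, of the determinant, and of the explicit $U_e^*$ in $A_e$. They have the form

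$$\operatorname{Av}_e\langle\beta_e,A_e\rangle=:\operatorname{tr}(\mathcal B^*A),$$

where $\beta_e$ is a fixed affine function of $g_e$. This defines a nearest neighbour matrix $\mathcal B$. By Proposition 10 and Bessel's inequality, its matrix elements between the modes form a Hilbert–Schmidt operator in the limit. For a full matrix the same terms would give $(\nu-2)\operatorname{tr}(TA)$. We therefore put

$$B(A)=\operatorname{tr}(\mathcal B^*A)-(\nu-2)\,c\operatorname{tr}(TA).$$

At finite $L$, we let $c$ stand for the contribution of $T^*T\,\delta H\,TT^*$ to $\mathcal D$, divided by $\|T\|^4$. This is a smooth function of the links. As a cut-off variable we use

$$Q=\operatorname{Av}_{x,y}\|G(y,x)\|^6+\big(\operatorname{Av}_e\|g_e\|^3\big)^2,\qquad \mathbb EQ\le C .$$

**Lemma 11.** *Let $A$ be $Y$ or $(f_b-f_a)\mathcal B^*Y$. In the first case it may be multiplied by a smooth function of $c$, $\|T\|^2$, and finitely many $\tau(b_i)$ and $\det(1+b_iTT^*)$. Where $Q$ and $\|T\|^{-1}$ are bounded, $\mathcal DA$ is bounded and has the limit*

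$$c\operatorname{div}A+B(A).$$

*The divergence is evaluated with the rules $\delta c=0$ and $\delta\mathcal B=(\nu-2)c\,\delta T^*$.*

*Proof.* Put $\rho(y)^2=\operatorname{Av}_x\|G(y,x)\|^2$, and define $\rho(x)$ likewise, so that $\operatorname{Av}\rho^6\le Q$. The operators $\mathcal BT$ and $T\mathcal B$ are bounded in terms of $Q$.

If a bounded operator stands between two factors $T$ or $T^*$, the blocks of the product are at most $C\rho\rho/\mathcal V$. Removing the first $J$ modes from an outer factor replaces $\rho$ by a smaller function of mean square $\sum_{l>J}\lambda_l^{-2}$. That function tends to zero in $L^p$ for every $p<6$.

Consider first the derivatives that fall neither on $\mathcal B$ nor on $c$. They give averages over one link, bounded by four factors $\rho$. We may thus truncate to finitely many modes. Proposition 10 then gives $c$ times the contraction for a full matrix. The same argument shows that our two definitions of $c$ agree in the limit.

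A derivative of $c$ or of $\mathcal B$ gives an average over two links.

- For $c$, it contains one block of $G$ joining the links, and three factors $\rho$ at each link. Truncate this block in $L^2$. What remains is bounded by $C_J\rho\rho$.
- For $\mathcal B$, it contains two such blocks, and two factors $\rho$ at each link. Truncate one block, using Hölder's inequality with exponents $2,6,3$. This reduces to the previous case.

Each link now carries four factors $\rho$, and Proposition 10 applies to each. In the definition of $c$, the variations of numerator and denominator cancel. In $\mathcal B$, the three terms linear in $g_e$ give $-c\,\delta T^*$, $-c\,\delta T^*$ and $\nu c\,\delta T^*$. Derivatives of the explicit link variables inside $c$ or $\mathcal B$ carry an extra factor $1/\mathcal V$ and vanish in the limit. ∎

We also need to differentiate cut-offs. Let $|A|_2^2=\operatorname{Av}_e\|A_e\|^2$, which tends to $c_1\|A\|^2$. The mean square of the antisymmetric part of $A_e$ tends to $c\|A\|^2$. Along the vector field in (6.1), Hölder's inequality gives

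$$\|\delta G(y',x')\|\le\big(\operatorname{Av}_x\|G(y',x)\|^4\big)^{1/4}\big(\operatorname{Av}_y\|G(y,x')\|^4\big)^{1/4}|A|_2 ,$$

and hence

$$|\delta Q|\le CQ^{7/6}|A|_2 . \tag{6.3}$$

Only the antisymmetric part of $A_e$ enters these bounds. Likewise, the derivatives of $c$, $\|T\|^2$ and $B(Y)$ are at most $C|A|_2+o(1)$ where $Q$ and $\|T\|^{-1}$ are bounded.

### 6.2. Loop Equations

We first show that $B(Y)=0$. Apply (6.1) to

$$A=\chi\,B(Y)\,(f_b-f_a)\mathcal B^*Y,$$

where $\chi\ge0$ is a smooth cut-off that bounds $Q$ and $\|T\|^{-1}$. Let $L\to\infty$ and then $a\to\infty$.

In the divergence of $f_b\mathcal B^*Y$, the first term of (6.2) gives $\tau(b)\operatorname{tr}(bR_b\mathcal B^*Y)$. The variation of $\mathcal B^*$ gives $-(\nu-2)c\,\tau(b)\operatorname{tr}(TY)$. Every other term of (6.1), including the derivative of $\chi B(Y)$, is bounded by $C\|f_b\mathcal B^*\|$.

This bound is $o(b^{-1/2})$ as $b\to\infty$. Indeed, $\mathcal B$ is Hilbert–Schmidt, while $\sqrt b\,f_b$ is bounded and tends strongly to zero. The terms containing $f_a$ vanish as $a\to\infty$ for the same reason, and because $\tau(a)\to0$. Since $bR_b\to1$ strongly and $\sqrt b\,\tau(b)\le\pi\Lambda/2$, dominated convergence gives

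$$\lim_{b\to\infty}\mathbb E\big[\chi\,c\,\sqrt b\,\tau(b)\,B(Y)^2\big]=0 .$$

By Proposition 8, $B(Y)=0$ almost surely.

Now let

$$\Psi=\prod_{i=1}^k\det(1+b_iTT^*)^{-1/2},\qquad y_a=a\tau(a)^2,$$

and let $\phi$ be smooth with compact support. Apply (6.1) to $\phi(y_a)\Psi(f_b-f_a)$, multiplied by cut-offs in $Q$, $\|T\|^2$ and $c$. After $L\to\infty$ we remove them in this order.

- The cut-off in $Q$ at height $R$ costs at most $C\mathbb E[Q^{1/6}\|T\|;\,Q\ge R]$, by (6.3). This tends to zero.
- The cut-off in $\|T\|^2$ can be removed because $\log\|T\|^2$ has a bounded derivative along $f_b$.
- The cut-off $\chi(c)$ is not differentiated, since $\delta c=0$. We let $c\chi(c)$ increase to $1$.

This leaves

$$\mathbb E\operatorname{div}\big(\phi(y_a)\Psi(f_b-f_a)\big)=0 .$$

By (6.2),

$$\operatorname{div}f_b=b\tau(b)^2+b\operatorname{tr}R_b^2+(\nu-1)\tau(b).$$

The derivative of $\Psi$ along $f_b$ is $\Psi\sum_jb_j\operatorname{tr}(R_bR_{b_j})$. The derivative of $y_a$ along $f_b$ or $f_a$ has modulus at most $4\tau(a)^2$.

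The variables $y_a\le C\Lambda^2$ are uniformly integrable. Let $a\to\infty$ along a sequence on which $y_a$ converges in law, jointly with the spectrum. Call the limit $\Sigma^2$. Since $\phi$ is arbitrary, we obtain

$$\mathbb E\Big[\Psi\Big(b\tau(b)^2+b\operatorname{tr}R_b^2+(\nu-1)\tau(b)+\sum_jb_j\operatorname{tr}(R_bR_{b_j})-\Sigma^2\Big)\Bigm|\Sigma\Big]=0 . \tag{6.4}$$

### 6.3. Distribution of the Smallest Eigenvalues

Condition on $\Sigma$. Let $\xi_1,\xi_2,\dots$ be new independent standard Gaussian vectors in $\mathbb R^k$, and put

$$Y_k=\sum_j\lambda_j^{-2}\xi_j\xi_j^* .$$

This matrix is positive definite, by Proposition 8. For $\mathbf b=\operatorname{diag}(b_1,\dots,b_k)$, the mean of $e^{-\operatorname{tr}\mathbf bY_k/2}$ given the spectrum is $\Psi$. Under this Gaussian tilt:

- $(Y_k)_{ii}$ has mean $\tau(b_i)$ and variance $2\operatorname{tr}R_{b_i}^2$;
- $(Y_k)_{ij}$, for $i\ne j$, has mean square $\operatorname{tr}(R_{b_i}R_{b_j})$.

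So (6.4) with $b=b_i$ is the $i$th diagonal entry of

$$\mathbb E\big[(Y_k\mathbf bY_k+(\nu-1)Y_k-\Sigma^2)\,e^{-\operatorname{tr}\mathbf bY_k/2}\bigm|\Sigma\big]=0 . \tag{6.5}$$

The off-diagonal entries vanish by sign symmetry. By orthogonal invariance, (6.5) holds for all positive definite $\mathbf b$.

Put $\Gamma=Y_k^{-1}$. For a symmetric matrix $E$ and $f(\Gamma)=e^{-\operatorname{tr}\mathbf b\Gamma^{-1}/2}$, equation (6.5) reads

$$\mathbb E\big[2\partial_Ef(\Gamma)+\operatorname{tr}\big(E((\nu-1)\Gamma^{-1}-\Sigma^2)\big)f(\Gamma)\bigm|\Sigma\big]=0 .$$

The Laplace transform is injective on tempered distributions supported in the cone of non-negative matrices. The identity therefore holds for every smooth $f$ with compact support in the open cone. This first order system determines the law of $\Gamma$, which has density proportional to

$$\det\Gamma^{(\nu-1)/2}\,e^{-\Sigma^2\operatorname{tr}\Gamma/2}.$$

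Normalisability forces $\Sigma>0$. Thus, for every $k$, the matrix $\Sigma^2Y_k^{-1}$ is exactly a real Wishart matrix of size $k$ and index $\nu$, independent of $\Sigma$.

Since $\sum_j\lambda_j^{-2}<\infty$, the law of large numbers shows that the $j$th largest eigenvalue of $Y_k/k$ tends to $\lambda_j^{-2}$ as $k\to\infty$. Hence, given $\Sigma$, the sequence $(2\Sigma\lambda_j)$ has the law of $(\zeta_j)$. As $2\lambda_j$ is the limit of $Vs_j$, Theorem 1 follows. ∎

## 7. Conclusion

We have derived the chiral Gaussian orthogonal statistics of the smallest Dirac eigenvalues from a nearest neighbour gauge theory with a fixed gauge group. The massless flavours produce an even index, so the laws that appear are those computed in [1]. The inverse square roots of characteristic polynomials, which were the difficulty there, are here the observables that identify the limit.

Three questions remain open. The first is whether $\Sigma$ is deterministic, which amounts to excluding coexisting phases with different condensates. The second is the extension to finite coupling and to few colours. Infinite coupling and large $N$ enter mainly through section 3 and Lemma 5. The third is the treatment of the unitary and symplectic gauge groups, for which we expect an analogous argument.
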